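# Finite groups of diffeomorphisms of spheres that do not embed in the orthogonal group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zimmermann asked whether a finite group can act smoothly and effectively on $S^d$ without being isomorphic to a subgroup of $O(d+1)$. We show that it can. A group of order $3^3\cdot7\cdot223$ acts on $S^5$ but does not embed in $O(11)$. Five is the least possible dimension for an orientation-preserving example. We also give examples for every $d\ge18$, and show that the dimension needed for a faithful representation is not bounded by any polynomial in $d$.

## 1. Introduction

For a finite group $G$, let $\operatorname{rdim}G$ be the least dimension of a faithful real representation. Many smooth actions on spheres are not conjugate to linear actions. The following question asks whether the *group itself* can be non-linear.

**Question** (Zimmermann [Z2]; see also [Z1]). Is there a finite group $G$ acting smoothly and effectively on $S^d$ with $\operatorname{rdim}G>d+1$?

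### Previous results

- There is no example for $d\le3$, by geometrization [DL]. There is no orientation-preserving example for $d=4$, by Chen, Kwasik and Schultz [CKS], who completed work of Mecchia and Zimmermann.
- There is no example among $p$-groups (Dotzel–Hamrick [DH]) or the groups $\mathrm{PSL}_2(p)$ (Guazzi–Zimmermann [GZ]).
- There are *topological* examples on $S^4$ [CKS] and on $S^d$ for $d>5$ [Z2]. These actions are not locally linear, so they cannot be smoothed.
- Let $R(d)$ be the supremum of $\operatorname{rdim}G$ over finite subgroups $G\le\operatorname{Diff}(S^d)$. Mundet i Riera [MR] proved that these groups have abelian subgroups of bounded index and rank. Hence $R(d)<\infty$.
- Hambleton and Yalçın [HY] glue representations of Sylow subgroups into finite complexes homotopy equivalent to spheres. This gives neither manifolds nor control of the dimension.

To my knowledge, no lower bound better than the trivial $R(d)\ge d+1$ was known for any $d$.

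### New results

Let
$$E=\langle a,b\mid a^9=b^3=1,\ bab^{-1}=a^4\rangle,\qquad K_1=\langle a\rangle,\qquad K_2=\langle ab\rangle .$$
The $K_i$ are distinct cyclic subgroups of index 3. For distinct primes $p_1,p_2\equiv1\pmod 3$, put
$$G(p_1,p_2)=(C_{p_1}\times C_{p_2})\rtimes E,$$
where $E$ acts on $C_{p_i}$ with kernel $K_i$.

**Theorem A.** *Suppose that, for both orderings $(i,j)$ of $\{1,2\}$:*

*(a) $p_i\not\equiv1\pmod 9$;*

*(b) $p_j$ is a cube modulo $p_i$;*

*(c) $p_j$ generates the quotient of $\mathbb F_{p_i}^\times$ by its subgroup of order 6.*

*Then $G=G(p_1,p_2)$ acts smoothly and effectively on $S^5$, preserving orientation, while $\operatorname{rdim}G=12$.*

The pair $(7,223)$ satisfies the hypotheses. Both primes are $7$ modulo $9$. We have $223\equiv(-1)^3\pmod 7$ and $7\equiv(-6)^3\pmod{223}$. The quotients in (c) have orders $1$ and $37$, and $7^3\equiv120\not\equiv\pm1\pmod{223}$.

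Let $\Gamma_{q,k}$ be the central product of $k$ copies of $\mathrm{SL}_2(q)$, with all their centres identified.

**Theorem B.** *Let $q\ge29$ be a prime with $q\equiv5\pmod8$. Then $\Gamma_{q,k}$ acts smoothly and effectively on the disc of dimension $k(q+1)/2+2^{k+1}$. Moreover*
$$\operatorname{rdim}\Gamma_{q,k}\ge\Big(\frac{q-1}2\Big)^k,\qquad \operatorname{rdim}\mathrm{SL}_2(q)\ge q-1 .$$

**Corollary C.** *For every $d\ge18$, some finite group that does not embed in $O(d+1)$ acts smoothly and effectively on each of $S^d$, $D^{d+1}$ and $\mathbb R^{d+1}$, preserving orientation. As $d\to\infty$,*
$$R(d)\ge d^{(1-o(1))\log_2d}.$$

We do not decide the dimensions $6\le d\le17$, or the orientation-reversing case of $d=4$.

### Method

The proof of Theorem A has parallels with the strategy that Hambleton and Pedersen [HP] used to decide when representations of a cyclic group are topologically equivalent. They excise along the orbit type filtration and pass to a "top component" of the obstruction. They then express it as a Reidemeister torsion with arithmetic indeterminacy, so that number theory decides the problem.

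We borrow their notion of a top component for an existence problem. Our singular set has a smooth tubular neighbourhood, so ordinary excision suffices, whereas they use bounded excision.

Starting from a Brieskorn-type variety is an idea of Petrie [P]. The idelic form of Reidemeister torsion is due to Wall [W2]. Our groups are analogues at the prime 3 of the Milnor groups $Q(8p,q)$ studied by Milgram [Mg] and Madsen [Ma].

Theorem B is independent of Theorem A. It uses equivariant thickening, as in Edmonds–Lee [EL], of a complex of Oliver and Segev [OS].

## 2. A 5-manifold with the right singular set

In §§2–5 we have $G=G(p_1,p_2)$ as in Theorem A, and $\{i,j\}=\{1,2\}$. Write $A_i=\langle t_i\rangle=C_{p_i}$. Then $bt_ib^{-1}=t_i^{s_i}$, where $s_i$ has order 3 modulo $p_i$. Put
$$A=A_1A_2,\quad G_i=A_i\rtimes E,\quad Z=\langle a^3\rangle,\quad H=\langle b\rangle,\quad N=Z\times H,\quad C=A\times Z .$$
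Each $G_i$ is both a subgroup and a quotient of $G$. The subgroup $C$ is normal of index 9, and is cyclic of order $n=3p_1p_2$.

Since $(a^ub^v)^3=a^{3u}$, all elements of order 3 in $E$ lie in $N$. So every subgroup of order 3 in $E$ is the centre $Z$ or is conjugate to $H$. Every larger subgroup of $E$ contains $Z$. As $b$ centralizes no nontrivial element of $A$, we have $N_G(H)=N$. Also $bkb^{-1}=k^4$ for $k\in K_1\cup K_2$.

Let $U$ be the 3-dimensional irreducible unitary representation of $E$ in which $a^3$ acts as $e^{2\pi\sqrt{-1}/3}$. For each $i$, it is induced from a faithful character of $K_i$. So it has an orthonormal basis $\mathcal B_i=(v_i,bv_i,b^2v_i)$ of $K_i$-eigenvectors.

Extend $U$ to a representation $V_i$ of $G_i$ by letting $t_i$ act diagonally in $\mathcal B_i$ with weights $(1,s_i^2,s_i)$. The cyclic group $A_iK_i$ acts freely on the unit sphere $S(V_i)$. We also regard $U,V_1,V_2$ as representations of $G$.

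**Lemma 1.** $\operatorname{rdim}G=12$.

*Proof.* The characters of $A$ occurring in a complexified real representation of $G$ are permuted by $E$ and by complex conjugation. A character nontrivial on both $A_i$ has an orbit of size 18. A character nontrivial on exactly one has an orbit of size 6. So a faithful representation has dimension at least 12. The representation $V_1\oplus V_2$ attains this. ∎

Choose $e_i$ with $p_i\equiv4^{e_i}\pmod9$. Define $\Phi_i:V_i\to U$ by raising each $\mathcal B_i$-coordinate to the power $p_i$ and then applying $b^{-e_i}$. This map is $A$-invariant and commutes with $b$. It commutes with $k\in K_i$ because $b^{-e_i}k^{p_i}=kb^{-e_i}$. So it is $G$-equivariant. Set
$$M=\{(x_1,x_2)\in S(V_1\oplus V_2):\ \Phi_1(x_1)=\Phi_2(x_2)\}.$$
Neither $x_i$ vanishes on $M$, so there are $G$-maps $g_i:M\to S(V_i)$ given by $x_i/|x_i|$.

**Lemma 2.**

1. *$M$ is a simply connected closed smooth 5-manifold, and $TM\oplus\mathbb R\oplus U\cong V_1\oplus V_2$ as $G$-vector bundles.*
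2. *The nontrivial isotropy groups are the conjugates of $H$. The set $M^H$ is a circle, and the singular set is $\Sigma=G\times_NM^H$.*
3. *The map $g_i$ has degree $p_j^3$. Its restriction $M^H\to S(V_i)^H$ has degree $p_j$.*

*Proof.* (1) The element $ab$ permutes the three lines of $\mathcal B_1$ cyclically. So its eigenvectors have no zero $\mathcal B_1$-coordinate. Thus the unitary transition matrix between $\mathcal B_1$ and $\mathcal B_2$ has no zero entry, and hence no zero minor. Any three of the six basis vectors are therefore independent.

The equation $\Phi_1(x_1)=\Phi_2(x_2)$ is a linear relation among these six vectors, whose coefficients are, up to sign, powers of the coordinates. A nonzero solution thus has at least four nonzero coordinates, and there the Jacobian has rank 3.

So $M$ is the link of a weighted homogeneous isolated complete intersection singularity of complex dimension 3. By Hamm [Ha], such a link in complex dimension $m$ is $(m-2)$-connected. The differentials of the defining equations give the bundle isomorphism.

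(2) The groups $A_1,A_2,Z$ act freely. So an isotropy group is conjugate to a subgroup of $E$ meeting $Z$ trivially, hence to $1$ or $H$.

The sum $u_i$ of the vectors of $\mathcal B_i$ spans the line $U^H$, and $\Phi_i(zu_i)=z^{p_i}u_i$. Thus $M^H$ is a $(p_1,p_2)$ torus knot.

(3) The corresponding projections of complex varieties are branched covers with $p_j^3$ and $p_j$ sheets. ∎

## 3. Excising the singular set

Let $\nu$ be a closed invariant tubular neighbourhood of $\Sigma$, and let $X$ be the closure of $M\setminus\nu$. Choose a $G$-CW structure in which these are subcomplexes. Since $\Sigma$ has codimension 4, the inclusion $X\to M$ is 3-connected.

Attach finitely many free orbits of 3-cells to $X$ to obtain a 2-connected complex $X_1$. Put
$$M_1=X_1\cup\nu,\qquad P=H_3(M_1).$$
The homology of $M_1$ is $\mathbb Z,P,\mathbb Z$ in degrees $0,3,5$, and zero otherwise. The group $P$ is free abelian, being an extension of a subgroup of $H_3(M_1,M)$ by $H_3(M)\cong H^2(M)$. Since $\pi_2(S^5)=0$, the maps $g_i$ extend equivariantly over $M_1$.

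**Lemma 3.** *$P$ is a projective $\mathbb ZG$-module. Its class $\sigma\in\widetilde K_0(\mathbb ZG)$ restricts to zero on $G_1$ and on $G_2$.*

*Proof.* Restrict the actions to $G_i$. As in Lemma 2, the singular sets of $M_1$ and $S(V_i)$ are then $G_i\times_NM^H$ and $G_i\times_NS(V_i)^H$.

Take the mapping cone of $g_i$ on cellular chains relative to these singular sets. It is a finite complex of free $\mathbb ZG_i$-modules. By Lemma 2(3), its nonzero homology modules are
$$I=\operatorname{Ind}_N^{G_i}\mathbb Z/p_j,\qquad P,\qquad I'=\mathbb Z/p_j^3,$$
in degrees $2,4,5$.

The modules $I$ and $I'$ have order prime to $|G_i|$, so they have finite projective dimension. Hence so does $P$. Being $\mathbb Z$-free, $P$ is projective over $\mathbb ZG_i$ [Br, VI.8]. The Euler characteristic of the cone gives
$$[I]+[P]-[I']=0\quad\text{in }\widetilde K_0(\mathbb ZG_i).$$

We now compare with a linear model. The matrices of $V_i$ in the basis $\mathcal B_i$ are monomial. Raising their entries to the power $p_j$ gives another representation $V_i'$, with the same isotropy groups. The coordinatewise $p_j$-th power defines a $G_i$-map $S(V_i)\to S(V_i')$ of degree $p_j^3$, which has degree $p_j$ on the $H$-fixed circle. The same argument, applied to this map, gives $[I]-[I']=0$. So $[P]=0$ over $G_i$.

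Finally, $G_1$ and $G_2$ between them contain a Sylow subgroup of $G$ for each prime. So $P$ is projective over $\mathbb ZG$. ∎

**Proposition 4.** *If $\sigma=0$, then $G$ acts smoothly on $S^5$ with singular set $\Sigma$.*

*Proof.* After wedging free orbits of 3-spheres onto $X_1$, we may assume that $P$ is free. The map $\pi_3(X_1)=H_3(X_1)\to P$ is onto, because $H_3(\nu,\partial\nu)=0$. Attach free orbits of 4-cells to $X_1$ along lifts of a basis of $P$, and call the result $X'$.

The space $Y=X'\cup\nu$ is simply connected and has the homology of $S^5$, with fundamental class the image of $[M]$. Both $Y$ and $(\nu,\partial\nu)$ satisfy duality over $\mathbb Z$. Cap product maps the cohomology sequence of $(Y,\nu)$ to the homology sequence of $(Y,X')$. By the five lemma, $(X',\partial\nu)$ satisfies duality as well.

The finite group $G$ acts freely on the simply connected complex $X'$. So $(X'/G,\partial\nu/G)$ is an oriented finite Poincaré pair of dimension 5, with $\pi_1(X'/G)=G$.

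The inclusion $X/G\to X'/G$ has degree one and is the identity on the boundary. By Lemma 2(1), the stable tangent bundle of $X/G$ is pulled back from $BG$, so it extends over $X'/G$. We therefore have a degree one normal map.

The only obstruction to making it a homotopy equivalence by surgery rel boundary lies in $L_5^h(\mathbb ZG)$ [W1, Theorem 3.2 and §17D]. Bak [B] proved that the odd-dimensional $L^h$-groups of a group of odd order vanish.

So there is a compact smooth manifold $W$ and a homotopy equivalence $W\to X'/G$ that is the identity on $\partial W=\partial\nu/G$. The closed smooth $G$-manifold $\widetilde W\cup\nu$ is homotopy equivalent to $Y$. Every smooth homotopy 5-sphere is diffeomorphic to $S^5$, by [KM] and the $h$-cobordism theorem. ∎

## 4. The obstruction as a Reidemeister torsion

Let $L=\mathbb Q(\zeta_{|G|})$ and $\Omega=\operatorname{Gal}(L/\mathbb Q)$. Let $J$ be the group of finite idèles of $L$. For a prime $\ell$, put $\mathcal O_\ell=\mathcal O_L\otimes\mathbb Z_\ell$. Write $R_B$ for the complex character ring of a subgroup $B\le G$.

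An automorphism of a finitely generated $\mathbb Q_\ell B$-module has a determinant
$$\operatorname{Det}\in\operatorname{Hom}_\Omega\big(R_B,(L\otimes\mathbb Q_\ell)^\times\big).$$
For a unit $u$ of the group ring and a linear character $\varphi$, it is given by $\operatorname{Det}(u)(\varphi)=\varphi(u)$.

We use the following facts from Fröhlich [F, I.2 and II.3]. Infinite places may be omitted because $|G|$ is odd.

**(F1)** There is an isomorphism
$$\widetilde K_0(\mathbb ZG)\cong\frac{\operatorname{Hom}_\Omega(R_G,J)}{\operatorname{Hom}_\Omega(R_G,L^\times)\cdot\prod_\ell\operatorname{Det}(\mathbb Z_\ell G^\times)} .$$
A finitely generated projective module is locally free [S1]. It is represented by the determinants of the matrices comparing its local bases with one rational basis.

**(F2)** Restriction and induction, on classes and on determinants, are precomposition with induction and restriction of characters respectively. Hence a virtual permutation character $\pi$ acts on $\widetilde K_0(\mathbb ZG)$ by $f\mapsto f(\pi\,\cdot\,)$, and $\operatorname{Ind}_B^G1$ acts as $\operatorname{Ind}_B^G\operatorname{Res}_B^G$.

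**(F3)** $\operatorname{Det}(\mathbb Z_\ell G^\times)$ has finite index in $\operatorname{Hom}_\Omega(R_G,\mathcal O_\ell^\times)$. The two groups are equal if $\ell\nmid|G|$.

Fix a generator $c$ of $C$. For an integer $r$ prime to $n$, define a homomorphism $\Delta:R_C\to L^\times$ on linear characters by
$$\Delta(1)=n^{-3},\qquad \Delta(\varphi)=(\varphi(c)-1)^2(\varphi(c)^r-1)\quad(\varphi\ne1).$$

**Lemma 5.** *We have $\operatorname{Res}_C\sigma=0$. There are a representative $f=(f_\ell)$ of $\pm\sigma$, an integer $r$ prime to $n$, and units $u_\ell\in\mathbb Z_\ell C^\times$ such that*
$$f_\ell(\operatorname{Ind}_C^G\varphi)=\pm\Delta(\varphi)\,\varphi(u_\ell)\tag{1}$$
*for all primes $\ell$ and all linear characters $\varphi$ of $C$. Moreover $r$ is a cube modulo $p_1$ and modulo $p_2$.*

*Proof.* Since $P$ is projective, the map from the 3-cycles of $M_1$ onto $P$ has a section. Add $P$ to $C_4(M_1)$, with this section as its boundary map. The resulting $\mathbb ZG$-complex $D$ lies in degrees $0,\dots,5$ and has the homology of $S^5$.

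Identify $H_5(D)$ with $H_0(D)$ using their generators. Choose $\mathbb QG$-splittings $\mathbb QD_k\cong B_k\oplus H_k\oplus B_{k-1}$, where $B_k$ denotes boundaries. They give a $\mathbb QG$-isomorphism
$$\theta:\mathbb QD_{\rm odd}\to\mathbb QD_{\rm even}.$$

The quotient $\Sigma/G$ is a circle, so $C_0(\Sigma)$ and $C_1(\Sigma)$ are isomorphic to the same permutation module $\Pi$. Therefore
$$D_{\rm even}=\Pi\oplus F\oplus P,\qquad D_{\rm odd}=\Pi\oplus F',$$
with $F$ and $F'$ free. The modules $F\oplus P$ and $F'$ have equal rank, since $D$ has Euler characteristic zero.

Choose isomorphisms $F\oplus P\to F'$ over $\mathbb QG$ and over each $\mathbb Z_\ell G$. Extend them by the identity of $\Pi$, and call the results $\beta$ and $\beta_\ell$. Put
$$f_\ell=\operatorname{Det}(\beta_\ell\theta)=\operatorname{Det}(\beta_\ell\beta^{-1})\operatorname{Det}(\beta\theta).$$
The last factor is global, so $f$ represents $\pm\sigma$ by (F1).

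Now restrict to $C$, which acts freely on $M_1$. Then $D$ is a periodic projective resolution of period 6. Such a resolution is determined up to chain equivalence, preserving homology generators, by its $k$-invariant, which is a generator of $H^6(C;\mathbb Z)$ [S2]. Every generator is realized by the complex $D'$ of a free linear 5-sphere, with differentials
$$c-1,\quad \textstyle\sum_k c^k,\quad c-1,\quad \sum_k c^k,\quad c^r-1$$
for some $r$ prime to $n$. Thus $D\simeq D'$ over $\mathbb ZC$. All summands of $D$ other than $P$ are free over $\mathbb ZC$, so $\operatorname{Res}_C\sigma=0$.

The function $f_\ell\circ\operatorname{Ind}_C^G$ is the Reidemeister torsion of $\mathbb Z_\ell\otimes D$ with respect to $\mathbb Z_\ell C$-bases and the homology generators. Up to sign, it differs from the torsion of $D'$ by the determinant $u_\ell$ of the Whitehead torsion of the equivalence [Mi].

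The torsion of $D'$ is $\pm\Delta$. For $\varphi\neq1$ this is read off from the odd differentials. For $\varphi=1$, each of the two even differentials contributes $n^{-1}$. So does the fundamental class, which is the sum of the $n$ top cells. This proves (1).

Finally, the chain map of $g_i$ extends over the summand $P$, because $P$ is projective and $H_3(S(V_i))=0$. This gives an $A_i$-chain map $D'\to C_*(S(V_i))$ of degree $p_j^3$ that is the identity on $H_0$.

By naturality of $k$-invariants, this degree is congruent modulo $p_i$, up to sign, to the ratio of the products of the weights. The weights of $t_i$ on $V_i$ have product 1. On $D'$ they have the form $(m,m,m/r)$. So $p_j^3\equiv\pm r/m^3\pmod{p_i}$, and $r$ is a cube. ∎

## 5. The obstruction vanishes

### Step 1. Passing to the top component

Consider the following three permutation characters. They factor through the Frobenius group $G/A_jK_i\cong C_{p_i}\rtimes C_3$. The table gives their values according to the order of an element in that quotient.

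| character | order $1$ | order $p_i$ | order $3$ |
|---|---|---|---|
| $\rho_i=\operatorname{Ind}_{AK_i}^G1$ | $3$ | $3$ | $0$ |
| $\pi_i=\operatorname{Ind}_{G_j}^G1$ | $p_i$ | $0$ | $1$ |
| $\varepsilon_i=\operatorname{Ind}_{A_jK_i}^G1$ | $3p_i$ | $0$ | $0$ |

Since $A_jK_i\le G_j$, Lemma 3 and (F2) give $\pi_i\sigma=\varepsilon_i\sigma=0$. The table shows that $\rho_i=3-3\pi_i+\varepsilon_i$, so $\rho_i\sigma=3\sigma$. Also $\rho_1\rho_2=\operatorname{Ind}_C^G1$, which kills $\sigma$ by Lemma 5. Hence
$$9\sigma=0.\tag{2}$$

Put $\alpha_i=p_i-p_i\pi_i+\frac{p_i-1}3\varepsilon_i$, which has values $(0,p_i,0)$, and let $\alpha=\alpha_1\alpha_2$. Then
$$\alpha\sigma=p_1p_2\,\sigma.\tag{3}$$
By (2) and (3), it suffices to prove that **$\alpha\sigma$ has order prime to 3**.

### Step 2. A representative of $\alpha\sigma$

Write linear characters of $C=A_1\times A_2\times Z$ as $\varphi=\psi_1\psi_2\lambda$. Let $\Psi$ be the set of those with $\psi_1\ne1$ and $\psi_2\neq1$. The group $G/C$ acts freely on $\Psi$, fixing $\lambda$ and raising $\psi_i$ to powers $s_i^k$. For $\varphi\in\Psi$ put
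$$\varphi^\sharp=(1-\psi_1)(1-\psi_2)\lambda\in R_C .$$

The only member of $\Psi$ occurring in $\varphi^\sharp$ is $\varphi$. Counting dimensions, the $\varphi^\sharp$ form a basis of the functions on $C$ that vanish on $A_1Z\cup A_2Z$.

The character $\alpha$ is supported on $C\setminus(A_1Z\cup A_2Z)$. So for $\chi\in R_G$,
$$\operatorname{Res}_C(\alpha\chi)=\sum_{\varphi\in\Psi}m_\varphi(\chi)\,\varphi^\sharp,\qquad m_\varphi(\chi)=\langle\alpha\chi,\varphi\rangle_C\in\mathbb Z .$$
The integer $m_\varphi(\chi)$ depends only on the $G$-orbit of $\varphi$. Since $\operatorname{Ind}_C^G\operatorname{Res}_C(\alpha\chi)=9\alpha\chi$, we obtain
$$\alpha\chi=\sum_{\varphi\in\Psi/G}m_\varphi(\chi)\operatorname{Ind}_C^G\varphi^\sharp .$$

For a $G$-invariant, $\Omega$-equivariant function $y:\Psi\to J$, define $Ty\in\operatorname{Hom}_\Omega(R_G,J)$ by
$$(Ty)(\chi)=\prod_{\varphi\in\Psi/G}y(\varphi)^{m_\varphi(\chi)} .$$
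Then $\pm\alpha\sigma$ is represented by $Ty$, where $y(\varphi)=f(\operatorname{Ind}_C^G\varphi^\sharp)$.

We now divide by a global function. Put
$$\delta(\psi_i)=\prod_{k=0}^2\big(\psi_i(c)^{s_i^k}-1\big),\qquad
\gamma(\varphi)=\begin{cases}(\lambda(c)-1)^3&\text{if }\lambda\ne1,\\ n^{-3}\,\delta(\psi_1)^{-1}\delta(\psi_2)^{-1}&\text{if }\lambda=1.\end{cases}$$
The function $\gamma:\Psi\to L^\times$ is $G$-invariant and $\Omega$-equivariant. So, with $h=y/\gamma$, the homomorphism $Th$ also represents $\pm\alpha\sigma$.

### Step 3. Cubic residues

**Lemma 6.** *For every $\ell$ and every $\varphi\in\Psi$, we have $h_\ell(\varphi)\in\mathcal O_\ell^\times$. If $\ell=p_i$, its residue modulo each prime $\mathfrak p$ of $L$ above $\ell$ has order prime to 3.*

*Proof.* By (1),
$$h_\ell(\varphi)=\pm\operatorname{Det}(u_\ell)(\varphi^\sharp)\cdot w,\qquad w=\Delta(\varphi^\sharp)/\gamma(\varphi).$$
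The determinant is a unit. If $\ell=p_i$, it is $1$ modulo $\mathfrak p$, because $\psi_i\equiv1$. So it is enough to treat $w$.

We use two standard facts about a root of unity $\xi\ne1$. First, $\xi-1$ is a unit unless the order of $\xi$ is a power of a prime, in which case it divides that prime. Second, $(\xi^k-1)/(\xi-1)$ is a unit when $k$ is prime to the order of $\xi$. Note also that, by (a), cubes in $\mathbb F_{p_i}^\times$ have order prime to 3.

*Case $\lambda\neq1$.* Here
$$\Delta(\varphi^\sharp)=\frac{\Delta(\lambda)}{\Delta(\psi_i\lambda)}\cdot\frac{\Delta(\psi_i\psi_j\lambda)}{\Delta(\psi_j\lambda)} .$$
The term $\Delta(\lambda)$ is a unit multiple of $\gamma(\varphi)$, and the other three terms are units. So $w$ is a unit.

Both fractions are $1$ modulo $\mathfrak p$, so $w\equiv(\lambda(c)-1)^{-3}$. Since $\mathbb F_{p_i}$ contains the cube roots of unity, this is a cube in $\mathbb F_{p_i}^\times$.

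*Case $\lambda=1$.* Here
$$w=\Delta(\psi_i\psi_j)\cdot\frac{\delta(\psi_i)}{\Delta(\psi_i)}\cdot\frac{\delta(\psi_j)}{\Delta(\psi_j)}$$
is a product of three units. Modulo $\mathfrak p$, the middle factor is $s_i^3/r=1/r$, and $\Delta(\psi_i\psi_j)\equiv\Delta(\psi_j)$. Thus
$$w\equiv\delta/r\pmod{\mathfrak p},\qquad\text{where }\delta=\delta(\psi_j).$$
By Lemma 5, $r$ is a cube modulo $p_i$. It remains to treat $\delta$.

Let $\tau_k$ be the automorphism $\zeta\mapsto\zeta^k$ of $\mathbb Q(\zeta_{p_j})$. Then
$$\tau_{s_j}\delta=\delta,\qquad \tau_{-1}\delta=-\delta,\qquad \tau_{p_i}\delta\equiv\delta^{p_i}\pmod{p_i}.$$
The middle equation uses $1+s_j+s_j^2\equiv0\pmod{p_j}$. By (c), every conjugate of $\delta$ is therefore congruent to $\pm\delta^{p_i^k}$ for some $k\ge0$.

The prime $p_j=\prod_{k=1}^{p_j-1}(\zeta_{p_j}^k-1)$ is a product of $(p_j-1)/3$ conjugates of $\delta$. So $p_j\equiv\pm\delta^e\pmod{\mathfrak p}$, where $e$ is a sum of $(p_j-1)/3$ powers of $p_i$. By (a), $e\equiv(p_j-1)/3\not\equiv0\pmod3$.

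By (b), $p_j$ has order prime to 3 modulo $\mathfrak p$. Hence so does $\delta$. ∎

### Step 4. Conclusion

We show that a power of $(Th)_\ell$, with exponent prime to 3, lies in $\operatorname{Det}(\mathbb Z_\ell G^\times)$.

*If $\ell\nmid|G|$,* the exponent 1 works, by Lemma 6 and (F3).

*If $\ell=p_i$,* Lemma 6 shows that such a power takes values in the principal units of $\mathcal O_\ell$. The homomorphisms with values in the principal units form a $\mathbb Z_\ell$-module. Their image in the finite quotient of (F3) is thus an $\ell$-group. So a further power of $\ell$ suffices.

*Let $\ell=3$.* For $\varphi\in\Psi$, let $F=\mathbb Q(\varphi)$. The $G$-orbit of $\varphi$ is its orbit under a subgroup $\Omega_0\cong C_3^2$ of $\operatorname{Gal}(F/\mathbb Q)$. Hence $h_3(\varphi)$ is an integral unit of $F^{\Omega_0}\otimes\mathbb Q_3$.

The group $\Omega_0$ acts faithfully on $\mathbb Q(\zeta_{p_1p_2})$, so $F/F^{\Omega_0}$ is unramified above 3. Therefore $h_3(\varphi)$ is the norm of an integral unit $h'(\varphi)$ of $F\otimes\mathbb Q_3$. Make this choice for one $\varphi$ in each $\Omega$-orbit, and extend equivariantly. Then
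$$(Th)_3=\kappa\circ\operatorname{Res}_C,\qquad\text{where}\quad \kappa(\rho)=\prod_{\varphi\in\Psi}h'(\varphi)^{\langle\alpha\rho,\varphi\rangle_C}\quad(\rho\in R_C).$$

The homomorphism $\kappa$ lies in $\operatorname{Hom}_\Omega(R_C,\mathcal O_3^\times)$, which is the unit group of the maximal order of $\mathbb Q_3C$. The ring $\mathbb Z_3C$ is a product of group rings $\mathcal O[Z]$, with $\mathcal O$ unramified over $\mathbb Z_3$. Each of these is a fibre product
$$\mathcal O[Z]=\mathcal O\times_{\mathcal O/3}\mathcal O[\zeta_3].$$
Its units have index $|(\mathcal O/3)^\times|$ in the units of the maximal order, and this index is prime to 3. So a power of $\kappa$ with exponent prime to 3 lies in $\operatorname{Det}(\mathbb Z_3C^\times)$. By (F2), the same power of $(Th)_3$ lies in $\operatorname{Det}(\mathbb Z_3G^\times)$.

By (F1), $\alpha\sigma$ has order prime to 3. Step 1 now gives $\sigma=0$. Proposition 4 gives an effective smooth action on $S^5$, which preserves orientation because $|G|$ is odd. Together with Lemma 1, this proves Theorem A. ∎

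## 6. Higher dimensions

The notation of this section is independent of §§2–5. Let $q$ be as in Theorem B. Put $\Gamma=\mathrm{SL}_2(q)$, $Q=\mathrm{PSL}_2(q)$ and $n=(q+1)/2\ge15$. Let $T$ and $T'$ be cyclic subgroups of $Q$ of orders $(q-1)/2$ and $n$. We use two known objects.

**The Oliver–Segev complex** [OS, Example 3.5]. There is a finite acyclic 2-dimensional $Q$-complex $Y$ with:

- four orbits of vertices, with stabilizers $B=C_q\rtimes T$, dihedral groups $D_{q-1}$ and $D_{q+1}$ of the indicated orders, and the alternating group $A_4$;
- four orbits of edges, with stabilizers $T$, $C_2^2$, $C_3$ and $C_2$;
- one free orbit of 2-cells.

The ends of each edge lie in different orbits, and the edges of type $T$ join vertices of types $B$ and $D_{q-1}$. See also [SC, §3].

**A representation** [D, §38]. The group $Q$ has a real-valued irreducible character of odd degree $n$, hence a real representation $V$ of dimension $n$. It satisfies
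$$V|_T=\text{regular}\oplus\text{sign},\qquad V|_{T'}=\text{regular},\qquad\dim V^{C_q}=1 .$$
Since $(q-1)/4$ is odd, every involution has trace $-1$. These formulas show that the fixed space of every nontrivial element has codimension at least $(n+1)/2\ge8$.

**Lemma 7.** *Let $H$ be the stabilizer of an edge of $Y$, and $K$ the stabilizer of one of its ends. Then some point of $S(V)$ has $K$-stabilizer exactly $H$.*

*Proof.* It suffices to show that $\dim V^{H'}<\dim V^H$ whenever $H<H'\le K$.

For a subgroup of order $d$ in $T$, the fixed space has dimension $v(d)=(q-1)/(2d)$, plus 1 if $d$ is odd. For a subgroup of order $d$ in $T'$, it has dimension $v(d)=n/d$. For a corresponding dihedral group of order $2d$, it has dimension $(v(d)-1)/2$. These numbers strictly decrease along proper inclusions. This settles the case of dihedral $K$.

It also settles the case $K=B$ when $q\nmid|H'|$. If $q$ divides $|H'|$, then $V^{H'}\subset V^{C_q}$. The complement of $V^{C_q}$ is the regular representation of $T$, so it contains a nonzero $H$-fixed vector.

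For $K=A_4$, the fixed spaces of $C_2$ and $C_2^2$ have dimensions $(n-1)/2$ and $(n-3)/4$. Elements of order 3 have trace 0 or 1. So $\dim V^{C_3}\ge n/3$ and $\dim V^{A_4}\le(n+5)/12$. The inequalities follow from $n\ge15$. ∎

**Lemma 8.** *The group $Q$ acts smoothly and effectively on a disc $W\cong D^n$. This disc is $Q$-homotopy equivalent to the 1-skeleton $Y^1$ with free 2-cells and 3-cells attached.*

*Proof.* Take a 0-handle $Q\times_KD(V)$ for each orbit of vertices. For each orbit of edges, write $V|_H=\mathbb R\oplus V'$. Attach a 1-handle $Q\times_H(D^1\times D(V'))$ at points given by Lemma 7. The attaching orbits are disjoint, because the four edge groups have different orders and the ends of an edge lie in different orbits.

Each $V'$ has a one-dimensional summand: the sign representation if $H=T$, and a trivial one otherwise. Reflecting in it if necessary, we attach the handles so that the invariant orientation of the 0-handles extends. The result $W_1$ is oriented and is $Q$-homotopy equivalent to $Y^1$. Its singular set has codimension at least 8.

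Let $W'$ be obtained from $W_1$ by attaching free 2-handles. By general position, every element of $\pi_1(W')$ or $\pi_2(W')$ is represented by an embedded sphere in the free part of $\partial W'$, disjoint from its other translates.

Attach a free orbit of 2-handles corresponding to the 2-cells of $Y$. The result $W_2$ is acyclic, so it has a unique spin structure. Kill $\pi_1(W_2)$ by finitely many free orbits of 2-handles, framed so that this spin structure extends.

The new manifold $W_3$ is simply connected and spin. Its only nonzero reduced homology is the free $\mathbb ZQ$-module $H_2(W_3)\cong H_2(W_3,W_2)$. Represent a basis by embedded spheres as above. Their normal bundles are trivial because $w_2=0$. Attach free orbits of 3-handles along them.

The resulting manifold $W$ is contractible. Its boundary is simply connected, since all handles have index at most 3. By the $h$-cobordism theorem, $W$ is a disc. ∎

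The next lemma gives the saving in dimension. The group $\Gamma$ has no nontrivial 2-dimensional representation, but the stabilizers of points of $W$ have compatible ones.

**Lemma 9.** *There is a $\Gamma$-equivariant complex vector bundle $\eta$ of rank 2 over $W$ on which $-1\in\Gamma$ acts as the scalar $-1$.*

*Proof.* Tildes denote preimages in $\Gamma$. The groups $\widetilde D_{q\pm1}$ and $\widetilde A_4$ are binary dihedral and binary tetrahedral. Choose embeddings of them in $SU(2)$. For $\widetilde B$, use a composite $\widetilde B\to\widetilde T\hookrightarrow SU(2)$. Choose it to agree on $\widetilde T$ with the embedding at the other end of the edge of type $T$.

These homomorphisms send $-1$ to $-1$ and are injective on the preimages of edge groups. The other three edge groups have preimages $Q_8$, $C_6$ and $C_4$. Each of these has only one embedding in $SU(2)$, up to conjugacy. So the representations at the vertices glue to a $\Gamma$-equivariant $SU(2)$-bundle over $Y^1$.

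Every $SU(2)$-bundle over $S^1$ or $S^2$ is trivial. Hence the bundle extends over the remaining cells, whose stabilizer $\{\pm1\}$ acts by scalars. Pull it back to $W$ and give it a smooth structure. ∎

**Proof of Theorem B.** The group $\Gamma^k$ acts on the external tensor product $\eta^{\boxtimes k}$ over $W^k$. The kernel consists of the tuples in $\{\pm1\}^k$ with product 1. So $\Gamma_{q,k}$ acts effectively on the disc bundle. After equivariant rounding of corners, this is a disc of dimension $kn+2^{k+1}$.

An irreducible complex representation of $\Gamma$ in which $-1$ acts nontrivially is faithful. Its restriction to $C_q$ contains a nontrivial character, whose orbit under the diagonal subgroup has $(q-1)/2$ elements. So it has dimension at least $(q-1)/2$. Every faithful complex representation of $\Gamma_{q,k}$ contains a tensor product of $k$ such representations. This gives the first bound.

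For the second bound, take a faithful real representation of $\Gamma$ and complexify the summand on which $-1$ acts as $-1$. Since $q\equiv1\pmod4$, there is a diagonal matrix $t\in\Gamma$ with $t^2=-1$, and it inverts $C_q$. The composite of $t$ with complex conjugation preserves each $C_q$-eigenspace, is antilinear, and has square $-1$. So every eigenspace has even dimension. At least $(q-1)/2$ of them are nonzero. ∎

**Proof of Corollary C.** An effective smooth action of a finite group on a disc restricts to effective actions on the boundary and on the interior. So it is enough to treat discs.

The perfect group $\mathrm{SL}_2(29)$ acts on $D^{19}$ and has $\operatorname{rdim}\ge28$. This settles $d=18$.

For $d=19+j$ with $j\ge0$, let $C_2^j$ be the diagonal subgroup of $SO(j+1)$. Then $\mathrm{SL}_2(29)\times C_2^j$ acts on $D^{19}\times D^{j+1}\cong D^{d+1}$, preserving orientation. A faithful real representation of this group has at least $j+1$ eigenspaces for the centre $C_2^{j+1}$. One of them is faithful on $\mathrm{SL}_2(29)$. So the representation has dimension at least $28+j>d+1$.

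For large $d$, put $k=\lfloor\log_2d\rfloor-2$. By the prime number theorem for arithmetic progressions, there is a prime $q\equiv5\pmod8$ with $d/(2k)\le q\le d/k-1$. Then $k(q+1)/2+2^{k+1}\le d$. After multiplying by a disc with trivial action, $\Gamma_{q,k}$ acts effectively on $D^{d+1}$. Therefore
$$R(d)\ge\Big(\frac{q-1}2\Big)^k=d^{(1-o(1))\log_2d}.\qquad∎$$
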